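\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{quest}[theorem]{Question}

\newcommand{\PSH}{{\rm PSH}}
\newcommand{\vol}{{\rm Vol}}
\newcommand{\Amp}{{\rm Amp}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Leb}{{\rm Leb}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
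\newcommand{\fm}{\mathfrak{m}}
\newcommand{\f}{\varphi}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\subjclass[2020]{32W20, 32U05, 32Q15, 60G15, 28A78}
\keywords{K\"ahler manifold, envelope, contact set, Gaussian field, Hausdorff measure}

\begin{document}

\title[Random envelopes and Hausdorff measures]{Random envelopes and Hausdorff measures on contact sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Monge-Amp\`ere measure of the quasi-psh envelope of a fractional Gaussian field of index $0<\alpha<2$ on a compact K\"ahler manifold of dimension $n$. On the ample locus of any big class it is almost surely a universal multiple of the Hausdorff measure with gauge $r^{n\alpha}(\log\log(1/r))^{n/2}$, restricted to the contact set. Its support has dimension $n\alpha$. This answers, for continuous fields, a question of Berman and Lu on the complex analogue of the She-Aurell-Frisch conjecture.
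\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, and let $\theta$ be a smooth closed real $(1,1)$-form whose class is big. A continuous function $f$ on $X$ has an envelope, a contact set and an equilibrium measure:
\begin{gather*}
P_\theta(f):=\sup\{v\in\PSH(X,\theta)\;:\;v\le f\},\\
\cC_f:=\{P_\theta(f)=f\},\qquad \mu_f:=(\theta+dd^cP_\theta(f))^n .
\end{gather*}
For smooth $f$ the measure can be read off from the contact set:
\begin{equation}\label{eq: smooth}
\mu_f={\bf 1}_{\cC_f}(\theta+dd^cf)^n .
\end{equation}
This is due to Berman \cite{Ber09,Ber19} for integral classes and for nef classes, and to Di Nezza and Trapani \cite{DNT} in general. Di Nezza and Lu \cite{DNL} proved a contact formula in big and nef classes in which the obstacle is only a $\theta$-psh function of finite entropy (see \cite{DTT} for further results in big classes). In these formulas the measures are absolutely continuous.

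Much rougher obstacles appear in the work of Berman and Lu \cite{BL18}. They showed that the K\"ahler-Ricci flow starting from a K\"ahler form $\theta$ and twisted by $dd^cf$ converges, in the zero temperature limit, to $\theta+dd^cP_\theta(tf)$. This is a complex version of the inviscid Burgers equation, which is solved by the convex envelope of $x^2/2+tf(x)$. When $f'$ is a fractional Brownian motion of index $h$, She, Aurell and Frisch \cite{SAF92} conjectured that the contact set of this convex envelope has dimension $h$. This was proved by Sinai \cite{Sin92} for $h=1/2$ and by Molchan \cite{Mol17} for all $h\in(0,1)$. Berman and Lu asked for an extension of this picture to complex manifolds, or at least to Riemann surfaces.

Let $(e_k)$ be an orthonormal basis of real eigenfunctions of the Laplace-Beltrami operator $\Delta\geq 0$ of $\omega$, with eigenvalues $\lambda_k$. A \emph{fractional Gaussian field of index $\alpha>0$} is a random series
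\begin{equation}\label{eq: field}
f=\sum_{k}\sigma_k\xi_ke_k,\qquad \sigma_k>0,\qquad \lim_{k\to+\infty}\sigma_k\lambda_k^{(n+\alpha)/2}=1,
\end{equation}
where the $\xi_k$ are independent standard Gaussian variables. Almost surely $f\in C^a(X)$ for all $a<\alpha$, so $\alpha$ plays the role of $1+h$.

\begin{quest}\label{quest}
What is the dimension of the support of $\mu_f$ for such a field, and what replaces \eqref{eq: smooth}?
\end{quest}

We know of no earlier answer, even for $n=1$. Set
\[
g(r):=r^{n\alpha}\big(\log\log(1/r)\big)^{n/2},
\]
and let $\cH^g$ be the Hausdorff measure on $(X,\omega)$ defined by the sums $\sum_i g(\diam U_i)$. Our main result is the following.

\begin{theorem}\label{thm: main}
Let $f$ be a fractional Gaussian field of index $0<\alpha<2$ and assume $\{\theta\}$ is big. Then almost surely
\[
(\theta+dd^cP_\theta(f))^n=c_{n,\alpha}\,{\bf 1}_{\cC_f\cap\Amp(\theta)}\,\cH^g ,
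\]
where $c_{n,\alpha}\in(0,+\infty)$ depends only on $n$ and $\alpha$.
\end{theorem}

Here $\Amp(\theta)$ is the ample locus, which is all of $X$ for a K\"ahler class. The constant is given by the variational formula \eqref{eq: constant}. The proof relies on estimates which are sharp up to constant factors at every scale. Let $\cN_f(r)$ be the least number of balls of radius $r$ covering $\cC_f$.

\begin{theorem}\label{thm: size}
Under the same assumptions, as $r,\e\to0$,
\[
\bE\,\cN_f(r)\asymp r^{-n\alpha},\qquad
\bE\,\vol_\omega\{f-P_\theta(f)\le\e\}\asymp\e^{n(2-\alpha)/\alpha}.
\]
\end{theorem}

The upper bounds come from the fact that the total mass of $\mu_f$ is fixed. Adding a small logarithmic well to $f$ near a contact point creates mass there, so contact cannot be too likely. Bounding a contact probability by an expected mass, with the help of Cameron-Martin shifts, is also the strategy of \cite{Mol17}. Used directly, the shifts lose an unbounded factor. We avoid this loss by bounding their cost in terms of the very probability that we are estimating.

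The passage to the exact Hausdorff measure borrows two classical ideas. The unit ball of the Cameron-Martin space governs the constant, as in Strassen's law of the iterated logarithm \cite{Str64}. Most points have a scale at which the mass is exceptionally large, as in Talagrand's covering argument \cite{Tal95}. The model for the statement is the description of Brownian local time as a Hausdorff measure \cite{TW66,Per81}.

As an application we answer the first part of Question \ref{quest}.

\begin{corollary}\label{cor: dim}
Under the same assumptions, the following hold almost surely.
\begin{itemize}
\item[(i)] The support of $\mu_f$ is $\cC_f$. Every nonempty relatively open subset of it has Hausdorff and Minkowski dimension $n\alpha$.
\item[(ii)] If $\theta$ is a K\"ahler form, then for all $t>0$ simultaneously the support $X(t)$ of $(\theta+dd^cP_\theta(tf))^n$ satisfies $0<\cH^g(X(t))<+\infty$.
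\end{itemize}
\end{corollary}

Thus the dimension stays positive for $\alpha\le1$, where the value predicted in the real problem is zero. For $\alpha\geq2$ it equals $2n$ (see Section \ref{sec: flow}). The Gaussian free field on a Riemann surface, also mentioned in \cite{BL18}, corresponds to $\alpha=0$. It is not a function and we do not treat it.

\section{Preliminaries}

We fix $0<\alpha<2$, write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and set
\[
\beta:=\alpha/8,\qquad \gamma:=\min(\alpha,2-\alpha)/2,\qquad \kappa:=n(2-\alpha)/\alpha .
\]
The letters $c,C$ denote positive constants which do not depend on the point $x$, the obstacle $f$ or the radius $r$. Radii are always assumed small. Affine means real affine, so affine functions on $\bC^n$ are pluriharmonic. We let $\bB_R\subset\bC^n$ be the open ball of radius $R$ about $0$, and $\bD:=\overline{\bB}_3$.

\subsection{Envelopes and contact sets}

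All Monge-Amp\`ere measures are non-pluripolar products \cite{BEGZ10}. We write $\theta_v^n=(\theta+dd^cv)^n$ on $X$ and $\MA(v)=(dd^cv)^n$ in $\bC^n$. These products are multilinear and local in the plurifine topology. By \cite{Bou04} we can fix $\psi\in\PSH(X,\theta)$, smooth on $\Amp(\theta)$, with $\theta+dd^c\psi\geq c\,\omega$.

For $f\in C(X)$ the envelope $P_\theta(f)$ has minimal singularities. The measure $\mu_f$ has mass $\vol(\theta)>0$ and is carried by $\cC_f\cap\Amp(\theta)$ (see \cite[Lemma 2.7]{DNL}). The gap
\[
G_f:=f-P_\theta(f)\in[0,+\infty]
\]
is lower semicontinuous, so $\cC_f$ is compact. Since $P_\theta(f+h)\geq P_\theta(f)+\min h$,
\begin{equation}\label{eq: gap}
G_{f+h}\le G_f+h-\min h .
\end{equation}
The operator $P_\theta$ is $1$-Lipschitz for the uniform norm, and $f\mapsto\mu_f$ is weakly continuous. This makes all the events below measurable.

If $u,v\in\PSH(X,\theta)$ and $u$ has minimal singularities, the comparison principle says that $\int_{\{u<v\}}\theta_v^n\le\int_{\{u<v\}}\theta_u^n$. The domination principle says that $v\le u$ everywhere as soon as this holds $\theta_u^n$-almost everywhere. Both are in \cite[Section 2]{BEGZ10}. We will produce mass by means of the following consequence.

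\begin{lemma}\label{lem: comparison}
Let $V_0,V_1\in\PSH(X,\theta)$ coincide outside a Borel set $N$, and assume $V_0\le f$. Then $\mu_f(N)\geq\int_{\{V_1>f\}}\theta_{V_1}^n$.
\end{lemma}

\begin{proof}
Since $V_0\le P_\theta(f)\le f$, we have $\{V_1>f\}\subset\{P_\theta(f)<V_1\}\subset N$. Apply the comparison principle on the middle set.
\end{proof}

We also use the contact inequality: if $v\le w$ are $\theta$-psh, then
\begin{equation}\label{eq: contact}
{\bf 1}_{\{v=w\}}\theta_v^n\le{\bf 1}_{\{v=w\}}\theta_w^n .
\end{equation}
See \cite[Lemma 2.5]{DNL}. It is a consequence of the Bedford-Taylor maximum principle, and holds locally as well.

If $B\subset\bC^n$ is a ball and $F\in C(\overline B)$, let $P_BF$ be the largest psh minorant of $F$ on $B$, and $P_R:=P_{\bB_R}$. The measure $\MA(P_BF)$ is carried by $\{P_BF=F\}$, is weakly continuous in $F$, and is unchanged when an affine function is added to $F$. By \eqref{eq: contact}, every psh function $v\le F$ on $B$ satisfies
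\begin{equation}\label{eq: local}
{\bf 1}_{\{v=F\}}\MA(v)\le\MA(P_BF).
\end{equation}
In particular $\MA(P_{B'}F)\le\MA(P_BF)$ on $B$ when $B\subset B'$.

Finally we recall the Chern-Levine-Nirenberg (CLN) inequalities \cite{GZ17}. If $U\subset B$ is compact, $p$ is psh and $v$ is bounded and psh on $B$, then
\[
\int_U\MA(v)\le C\|v\|_\infty^n,\qquad\int_U|p|\,\MA(v)\le C\|p\|_{L^1(B)}\|v\|_\infty^n .
\]

\subsection{Charts and Sobolev estimates}

From a finite atlas we obtain, by complex affine changes, holomorphic charts $z_x$ centered at each $x\in X$ and isometric at $x$. They are defined, with uniform bounds, near $B(x,r_0)$, where
\[
B(x,r):=\{|z_x|\le r\}.
\]
On $B(x,r)$ they distort distances by a factor $1+O(r)$. We let $\Leb_{x,r}$ be the normalized Lebesgue measure of $B(x,r)$, and $\vartheta_x$ a local potential of $\theta$ with $|\vartheta_x|\le C|z_x|^2$. We fix a maximal $r/2$-separated set $X_r\subset X$. The balls $B(x,r)$, $x\in X_r$, cover $X$, and for each fixed $K$ the balls $B(x,Kr)$ have bounded overlap.

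For $h=\sum h_ke_k$ we write $\|h\|_{(a)}^2:=\sum(1+\lambda_k)^{n+a}h_k^2$ for the squared norm of the Sobolev space $H^{n+a}(X)$. We call $(1+\lambda_k)^{1/2}$ the frequency of $e_k$. The interpolation inequality $\|h\|_\infty\le C\|h\|_{L^2}^{\alpha/(n+\alpha)}\|h\|_{(\alpha)}^{n/(n+\alpha)}$ gives
\begin{equation}\label{eq: Bernstein}
\|h\|_\infty\le Cs^\alpha\|h\|_{(\alpha)}\quad\text{if all the frequencies of $h$ are at least }1/s,\quad s>0 .
\end{equation}

Let $\Pi$ be the orthogonal projection of $L^2(\bD)$ onto the affine functions. We rescale a function $h$ on $X$ by setting
\[
F_{x,r}h:=r^{-\alpha}(1-\Pi)\big(h\circ z_x^{-1}(r\,\cdot)\big),\qquad O_{x,r}(h):=\|F_{x,r}h\|_{C^\beta(\bD)} .
\]
Let $q_x$ be a fixed smooth nondecreasing function of $|z_x|^2$, equal to $|z_x|^2$ on $B(x,r_0/2)$ and constant outside $B(x,r_0)$. Our logarithmic wells are
\[
\Lambda_{x,r}:=\log(1+q_x/r^2)\geq0 .
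\]
They are psh on $B(x,r_0/2)$ and satisfy $dd^c\Lambda_{x,r}\geq-C\omega$ on $X$. We fix $a_0\in(0,1/4)$ such that $\psi+a\Lambda_{x,r}$ is $\theta$-psh for all $0\le a\le a_0$ and all $x,r$.

\begin{lemma}\label{lem: Sobolev}
For $a\in\{\alpha-\gamma,\alpha,\alpha+\gamma\}$ and $\f\in C_c^\infty(\bC^n)$ we have
\begin{gather}
\|F_{x,r}h\|_{C^{2\beta}(\bD)}\le Cr^{a-\alpha}\|h\|_{(a)},\label{eq: S1}\\
\|\f(z_x/r)\|_{(a)}\le C_\f\, r^{-a},\qquad\|\Lambda_{x,r}\|_{(a)}\le Cr^{-a}.\label{eq: S2}
\end{gather}
\end{lemma}

\begin{proof}
For $a\neq1$, \eqref{eq: S1} follows from the embedding $H^{n+a}\subset C^a$ by subtracting a Taylor polynomial of degree at most one. For $a=1$, split $h$ at frequency $1/r$ and use the same estimate with exponent $5/4$ for the low part and $3/4$ for the high part.

A function supported in a ball of radius $s$, whose derivatives of order $k$ are $O(s^{-k})$ for each $k\ge0$, has $H^{n+a}$ norm $O(s^{-a})$, by interpolation between integer orders. This gives the first bound in \eqref{eq: S2}. Inserting a dyadic partition of unity in
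\[
\Lambda_{x,r}=\max\Lambda_{x,r}-\int_{q_x}^{\max q_x}\frac{dt}{r^2+t}
\]
writes $\Lambda_{x,r}$ as a constant of size $O(\log(1/r))$ plus a sum of such functions with $s\asymp 2^jr$, $j\geq0$. The second bound follows.
\end{proof}

We let $\dot H$ be the completion of $C_c^\infty(\bC^n)$ for the norm $\|\f\|_{\dot H}:=\|\Delta^{(n+\alpha)/2}\f\|_{L^2}$. This norm is invariant under translations and under $\f\mapsto s^{-\alpha}\f(s\,\cdot)$. For $\chi\in C_c^\infty(\bC^n)$ we have
\begin{equation}\label{eq: cutoff}
\|\chi\,(h-\Pi h)\|_{H^{n+\alpha}(\bC^n)}\le C_\chi\|h\|_{\dot H}.
\end{equation}
Indeed the part of $h$ with frequencies at least $1$ is controlled in $H^{n+\alpha}$. The derivatives of any order $k\geq2$ of the other part are bounded, by the Cauchy-Schwarz inequality, since $k>\alpha$. Thus elements of $\dot H$ define continuous functions modulo affine ones, and weak convergence in $\dot H$ implies locally uniform convergence of $h-\Pi h$.

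\subsection{Gaussian fields}

We refer to \cite{Bog98} for the general theory. The Cameron-Martin space $\bH$ of \eqref{eq: field} has norm $\|h\|_\bH^2=\sum h_k^2/\sigma_k^2$, which is equivalent to $\|h\|^2_{(\alpha)}$. For $h\in\bH$ put $\xi(h):=\sum h_k\xi_k/\sigma_k$. For smooth $h$ this is a continuous linear function of $f$. The Cameron-Martin formula states that, for measurable $\Phi\geq0$,
\begin{equation}\label{eq: CM}
\bE\,\Phi(f+h)=\bE\big[\Phi(f)\,e^{\xi(h)-\|h\|_\bH^2/2}\big].
\end{equation}
If $T$ is a measurable seminorm with $T\le C\|\cdot\|_\bH$ on $\bH$, Gaussian concentration gives $\bP(T(f)>\bE T+t)\le e^{-t^2/2C^2}$. In particular the set
\[
\Omega_r:=\{f\;:\;\|f\|_{C^\beta(X)}\le\log(1/r)\}
\]
satisfies $\bP(f\notin\Omega_r)=O(r^k)$ for every $k$.

We will need the norm
\[
|h|_r:=\|h\|_\bH+r^{-\gamma}\|h\|_{(\alpha-\gamma)} .
\]
If $\nu$ is a signed measure on $\bD$, then
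\begin{equation}\label{eq: linear}
\int F_{x,r}f\,d\nu=\xi(h)\quad\text{for some $h\in\bH$ with}\quad|h|_r\le C\|\nu\|_{(C^{2\beta})^*}.
\end{equation}
Indeed $h_k=\sigma_k^2\int F_{x,r}e_k\,d\nu$, and the bound is dual to \eqref{eq: S1} with $a=\alpha$ and $a=\alpha+\gamma$.

\begin{lemma}\label{lem: chaining}
Let $F$ be a measurable map from a measure space with measure $Q$ to $C(\bD)$. Assume that for all signed measures $\nu$ on $\bD$,
\[
\int e^{\int Fd\nu}\,dQ\le C\exp\big(C\|\nu\|^2_{(C^{2\beta})^*}\big).
\]
Then $\int\exp(c\|F\|_{C^\beta}^2)\,dQ\le C'$, where $c,C'$ depend only on $C,n,\beta$.
\end{lemma}

\begin{proof}
The variables $F(\zeta)$ and $(F(\zeta)-F(\zeta'))/|\zeta-\zeta'|^{2\beta}$ have $L^q(Q)$ norms $O(\sqrt q)$. Fix $p>4n/\beta$. By Morrey's embedding for fractional Sobolev spaces, $\|F\|_{C^\beta}$ is controlled by the $L^p$ norms of these two expressions on $\bD$ and on $\bD\times\bD$. By Minkowski's inequality its $L^q(Q)$ norm is then $O(\sqrt q)$ for $q\geq p$. Expanding the exponential concludes the proof.
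\end{proof}

In particular $\bE\,O_{x,r}(f)^2\le C$. The next lemma is the only place where the value of the limit in \eqref{eq: field} matters.

\begin{lemma}\label{lem: blowup}
Let $\f\in C_c^\infty(\bC^n)$, and let $\nu\in C_c^\infty(\bB_3)$ be orthogonal to the affine functions. Uniformly in $x$, as $r\to0$,
\[
\|r^\alpha\f(z_x/r)\|_\bH\to\|\f\|_{\dot H},\qquad\bE\Big(\int\nu\,F_{x,r}f\Big)^2\to\|\nu\|_{\dot H^*}^2 .
\]
\end{lemma}

\begin{proof}
Consider the spectral measure of the operator $r^2(1+\Delta)$ at the vector $r^{-n}\f(z_x/r)$. By the small time asymptotics of the heat kernel, its Laplace transform converges, uniformly in $x$, to that of the spectral measure of the Euclidean Laplacian at $\f$. So these measures converge weakly, and the limit has no atom at $0$. The same holds for $\nu$, and is not affected by a Jacobian factor $1+O(r)$.

The two squared norms to be computed are the integrals of $t^{n+\alpha}$ and $t^{-n-\alpha}$ against these measures, up to the weights $(\sigma_k^2(1+\lambda_k)^{n+\alpha})^{\mp1}$. These weights are bounded, and tend to $1$ uniformly on $\{t\geq t_0\}$ for each $t_0>0$. The integrals of $t^{n+\alpha+\gamma}$ and $t^{-n-\alpha-\gamma}$ are bounded, by \eqref{eq: S2} and \eqref{eq: S1} respectively. This gives the uniform integrability needed to pass to the limit.
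\end{proof}

\subsection{The constant}

For $R\geq2$ we define
\[
\fm(R):=\sup\int_U\MA(P_R\f),
\]
where $\f\in C_c^\infty(\bC^n)$ satisfies $\|\f\|_{\dot H}\le1$, and $U$ is a compact set of diameter at most $1$ containing $0$. By \eqref{eq: local} this is nonincreasing in $R$. We set
\begin{equation}\label{eq: constant}
\fm:=\lim_{R\to+\infty}\fm(R),\qquad c_{n,\alpha}:=2^{n/2}\fm .
\end{equation}
We have $\fm(2)<+\infty$ by \eqref{eq: cutoff} and CLN. To see that $\fm>0$, decompose the psh function $\log(1+|\zeta|^2)$ as in Lemma \ref{lem: Sobolev} and keep the pieces of radius $O(R)$. This shows that it agrees on $\bB_R$, up to a constant, with a test function whose $\dot H$ norm is bounded independently of $R$.

By scaling and \eqref{eq: local}, if $\f$ is as above, $U$ is compact with $\diam U\le d$, and $B$ contains the ball of radius $Rd$ about a point of $U$, then
\begin{equation}\label{eq: scaling}
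\int_U\MA(P_B\f)\le\fm(R)\,d^{n\alpha}.
\end{equation}

\section{Monge-Amp\`ere mass near contact points}

In this section $f\in C^\beta(X)$ is deterministic and $u:=P_\theta(f)$. We set
\[
\cA_{x,r}:=\Big\{f\;:\;\min_{B(x,r)}G_f\le r^\alpha\Big\},\qquad Y^\e_{x,r}(f):=\Leb_{x,r}\{G_f\le\e\}.
\]

\begin{lemma}\label{lem: local}
We have $\mu_f(B(x,r))\le Cr^{n\alpha}(1+O_{x,r}(f))^n$. If $f\in\cA_{x,r}$, then
\begin{equation}\label{eq: spread}
\int G_f\,d\Leb_{x,r}\le Cr^\alpha(1+O_{x,r}(f)),
\end{equation}
and hence $Y_{x,r}^\e(f)\geq3/4$ for $\e\geq4Cr^\alpha(1+O_{x,r}(f))$.

If $v$ is a bounded psh function on $\bB_1$ and $U\subset\bB_1$ is compact, then \eqref{eq: spread} also holds for the image of ${\bf 1}_U\MA(v)$ in $B(x,r)$, with a constant depending on $v$ and $U$.
\end{lemma}

\begin{proof}
There is an affine function $\ell$ with
\[
|f+\vartheta_x-\ell|\le M:=Cr^\alpha(1+O_{x,r}(f))\quad\text{on }B(x,3r).
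\]
The function $p:=u+\vartheta_x-\ell$ is psh there and $|p+G_f|\le M$. So $p\le M$, and $p\geq-M$ on $\cC_f$. Since $\mu_f$ is carried by $\cC_f$, plurifine locality gives $\mu_f\le\MA(\max(p,-2M))$. The first claim follows from CLN after rescaling.

Assume $G_f(y)\le r^\alpha$ with $y\in B(x,r)$. The coordinate ball of radius $2r$ about $y$ lies between $B(x,r)$ and $B(x,3r)$. The mean of $p$ on it is at least $p(y)\geq-r^\alpha-M$, so the mean of $G_f\geq0$ is at most $r^\alpha+2M$. This proves \eqref{eq: spread}. The last claim follows from the second CLN inequality applied to $p$.
\end{proof}

The next lemma shows that a well creates mass. It holds at every point of $X$, including those outside the ample locus.

\begin{lemma}\label{lem: well}
There are constants $A,K,c>0$ with the following property. If $f\in\Omega_r$, $0<\delta<1$ and $Y_{x,r}^\delta(f)\geq3/4$, then
\[
\mu_{f+A\delta\Lambda_{x,r}}(B(x,Kr))\geq c\,\delta^n .
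\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_{x,r}$ and $z=z_x$. After subtracting constants we have $f(x)=0$ and $\sup_{B(x,r)}\psi=0$. We first claim that
\begin{equation}\label{eq: growth}
|f|\le C(1+\Lambda),\qquad\psi\le C(1+\Lambda),\qquad\Leb_{x,r}\{\psi\geq-C\}\geq3/4 .
\end{equation}
On $B(x,\sqrt r)$ we have $|f|\le Cr^{\beta/2}\log(1/r)\le C$. Elsewhere $|f|\le C\log(1/r)\le C\Lambda$. Next, $\sup_{B(x,s)}(\psi+\vartheta_x)$ is convex and increasing in $\log s$. Its increment between $r_0/2$ and $r_0$ is bounded uniformly in $x$, because $\psi$ is integrable and bounded above. So its slope is bounded for $s\le r_0/2$. The difference $\sup_X\psi-\sup_{B(x,r_0/2)}\psi$ is bounded for the same reason, and the second inequality follows. In particular $\psi\le C$ on $B(x,3r)$. The submean inequality at a point of $B(x,r)$ where $\psi=0$ then bounds $\int|\psi|\,d\Leb_{x,r}$, which gives the third one.

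For $K\geq3$ let $\Lambda'$ be equal to $\Lambda$ outside $B(x,Kr)$, and to
\[
\max\Big(\Lambda,\ \log(1+K^2)-1+\frac{|z|^2}{2K^2r^2}\Big)
\]
on $B(x,Kr)$. The first term is the larger one near $|z|=Kr$, and the second is the larger one near $B(x,r)$. Hence
\[
V_0:=(1-\delta)u+\delta(\psi+a_0\Lambda)-A\delta,\qquad V_1:=(1-\delta)u+\delta(\psi+a_0\Lambda')-A\delta
\]
are $\theta$-psh and coincide outside $B(x,Kr)$. By \eqref{eq: growth} we can fix $A$, independent of $K$, so that $V_0\le f':=f+A\delta\Lambda$.

The set $E:=B(x,r)\cap\{G_f\le\delta\}\cap\{\psi\geq-C\}$ has $\Leb_{x,r}(E)\geq1/2$. On it,
\[
V_1-f'\geq\delta\big(a_0\log(1+K^2)-C-2A\big),
\]
which is positive for $K$ large. By Lemma \ref{lem: comparison},
\[
\mu_{f'}(B(x,Kr))\geq\int_E\theta_{V_1}^n\geq\Big(\frac{a_0\delta}{2K^2r^2}\Big)^n\int_E(dd^c|z|^2)^n\geq c\,\delta^n.\qedhere
\]
\end{proof}

To reach the constant $\fm$ we need a better perturbation. We place an almost optimal profile on the slope of a shallow well. Write $\Lambda_0(\zeta):=\log(1+|\zeta|^2)$.

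\begin{lemma}\label{lem: profile}
Fix $0<\tau<a_0$. There exist a smooth function $\f$ and bounded functions $w_0,w_1$ on $\bC^n$, all supported in $\{1/6\le|\zeta|\le5/6\}$, compact sets $U\subset N\subset\bB_1$ with $\diam N>0$, and $\eta>0$ such that:
\begin{itemize}
\item[(i)] $\|\f\|_{\dot H}\le1+\tau$ and $\f+\tau\Lambda_0\geq0$;
\item[(ii)] $w_0+\tau\Lambda_0$ and $w_1+\tau\Lambda_0$ are psh;
\item[(iii)] $w_0\le\f$ everywhere, $w_1=w_0$ outside $N$, and $w_1=\f+\eta$ on $U$;
\item[(iv)] $\int_U\MA(w_1+\tau\Lambda_0)\geq(1-\tau)\,\fm\,(\diam N)^{n\alpha}$.
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1:} we find an extremal function. Choose $(\f_j,U_j)$ admissible for $\fm(j)$ with $\int_{U_j}\MA(P_j\f_j)\to\fm$. Along a subsequence, $\f_j$ converges weakly to some $h\in\dot H$ with $\|h\|_{\dot H}\le1$, and $U_j$ converges to a compact set $U_\infty$ in the Hausdorff metric. For fixed $R$, weak continuity and \eqref{eq: local} give
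\[
\int_{U_\infty}\MA(P_Rh)\geq\limsup_j\int_{U_j}\MA(P_R\f_j)\geq\fm .
\]

{\bf Step 2:} we cut it off. Let $\tau'>0$ be small, and write $h=h_0+h_1$ with $h_0\in C_c^\infty$ and $\|h_1\|_{\dot H}\le\tau'$. Fix $\chi\in C_c^\infty(\bB_2)$ equal to $1$ on $\bB_1$. By \eqref{eq: cutoff} and scaling, for $R$ large and a suitable affine $\ell$, the function
\[
\tilde h:=h_0+\chi(\cdot/R)(h_1-\ell)
\]
is supported in $\bB_{2R}$ and satisfies $\|\tilde h\|_{\dot H}\le1+C\tau'$ and $|\tilde h|\le C\tau'R^\alpha$. On $\bB_R$ it equals $h$ up to an affine function. A fine mollification $\tilde\f$ of $\tilde h$ obeys the same bounds, and $\MA(P_R\tilde\f)$ gives mass at least $(1-\tau')\fm$ to the closed $\tau'$-neighborhood of $U_\infty$. Let $\tilde U$ be the part of this neighborhood where $P_R\tilde\f=\tilde\f$. Let $\tilde N$ be the closed $2\tau'$-neighborhood of $U_\infty$.

Fix $\zeta_0$ with $|\zeta_0|=1/2$. Transport these objects by $\zeta\mapsto\zeta_0+\zeta/(8R)$ and multiply the functions by $(8R)^{-\alpha}$. We obtain $\f$ supported in $\{|\zeta-\zeta_0|<1/4\}$, a psh function $v\le\f$ on $\{|\zeta-\zeta_0|<1/8\}$, and compact sets $U\subset N\subset\{|\zeta-\zeta_0|<1/32\}$. They satisfy $v=\f$ on $U$ and
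\[
|\f|,|v|\le b:=C\tau',\qquad\int_U\MA(v)\geq(1-C\tau')\,\fm\,(\diam N)^{n\alpha}.
\]

{\bf Step 3:} we extend $v$. Take smooth functions $\chi_1,\chi_2,\chi_3$ with values in $[0,1]$ as follows. The function $\chi_1$ is $0$ for $|\zeta-\zeta_0|\le1/32$ and $1$ for $|\zeta-\zeta_0|\geq1/16$. The function $\chi_2$ is $1$ for $|\zeta-\zeta_0|\le1/4$ and $0$ for $|\zeta-\zeta_0|\geq1/3$. The function $\chi_3$ is $1$ on $U$ and is supported in $N$. Set
\[
w_0:=\max(v-3b\chi_1,-b\chi_2)\quad\text{on }\{|\zeta-\zeta_0|<1/8\},\qquad w_0:=-b\chi_2\quad\text{elsewhere}.
\]
The two definitions agree for $1/16\le|\zeta-\zeta_0|<1/8$. We have $w_0\le\f$, $w_0=v$ near $N$, and $dd^cw_0\geq-Cb\,dd^c\Lambda_0$. Let $w_1:=w_0+\eta\chi_3$, with $\eta$ so small that $\eta\,dd^c\chi_3\geq-b\,dd^c\Lambda_0$. All the properties hold once $\tau'$ is small compared with $\tau$. For (iv), note that $dd^c(w_1+\tau\Lambda_0)\geq dd^cv$ near $U$.
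\end{proof}

Given these data and a large constant $A'$, we define
\begin{equation}\label{eq: W}
W_{x,r}:=\f(z_x/r)+\tau\Lambda_{x,r}+A'\Lambda_{x,\sqrt r}\geq0,\qquad N_{x,r}:=z_x^{-1}(rN).
\end{equation}

\begin{lemma}\label{lem: sharp}
Fix a compact set $E\subset\Amp(\theta)$ and $M>0$. There is $t_0$ such that the following holds for $r$ small, $x\in E$ and $t_0r^\alpha\le\delta<1$. If $f\in\Omega_r\cap\cA_{x,r}$, $O_{x,r}(f)\le M$, and $f'\in C(X)$ satisfies $\|f'-f-\delta W_{x,r}\|_\infty\le\eta\delta/8$, then
\[
\mu_{f'}(N_{x,r})\geq(1-2\tau)\,\fm\,\delta^n(\diam N)^{n\alpha}.
\]
\end{lemma}

\begin{proof}
Subtract constants so that $f(x)=\psi(x)=0$. For $r$ small, $|\psi-f|\le\eta/16$ on $B(x,r^{1/4})$. Outside this ball $\psi-f\le C\log(1/r)\le A'\Lambda_{x,\sqrt r}$, and this fixes $A'$. Also $A'\Lambda_{x,\sqrt r}\le\eta/16$ on $B(x,r)$. The functions
\[
V_i:=(1-\delta)u+\delta\big(\psi+\tau\Lambda_{x,r}+w_i(z_x/r)\big)-\eta\delta/2,\qquad i=0,1,
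\]
are $\theta$-psh and coincide outside $N_{x,r}$. The bounds above give $V_0\le f'$ on $X$, and
\[
V_1-f'\geq\eta\delta/4-G_f\quad\text{on }z_x^{-1}(rU).
\]
Let $\nu$ be the image in $B(x,r)$ of ${\bf 1}_U\MA(w_1+\tau\Lambda_0)$. Then $\theta_{V_1}^n\geq\delta^n\nu$, and Lemma \ref{lem: comparison} yields
\[
\mu_{f'}(N_{x,r})\geq\delta^n\,\nu\{G_f<\eta\delta/4\}.
\]
By the last part of Lemma \ref{lem: local}, $\nu\{G_f\geq\eta\delta/4\}\le C(1+M)/(\eta t_0)$. We conclude by Lemma \ref{lem: profile}(iv), taking $t_0$ large.
\end{proof}

\section{The size of the contact set}

From now on $f$ is the field \eqref{eq: field}. In this section we prove Theorem \ref{thm: size}. Sums over $x$ run over $X_r$. We set
\[
p(\e):=\bE\,\vol_\omega\{G_f\le\e\},\qquad S(\e):=\sup_{\e'\geq\e}\frac{p(\e')}{\e'^{\,\kappa}} .
\]
The function $S$ is positive, finite and nonincreasing, and our aim is to show that it is bounded. Note that
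\begin{equation}\label{eq: sum}
\sum_x\bE\,Y_{x,r}^\e\asymp r^{-2n}p(\e),\qquad r^{-2n}(r^\alpha)^\kappa=r^{-n\alpha}.
\end{equation}

\begin{lemma}\label{lem: moments}
Let $\e\geq r^\alpha$ and $D:=r^{-2n}\e^\kappa S(\e)$. Let $h_x\in\bH$, $x\in X_r$, satisfy $\|h_x\|_\bH\le a$ and $|h_x|_r\le b$. Then for every $\tau>0$,
\begin{equation}\label{eq: moments}
\sum_x\bE\big[Y_{x,r}^\e\,e^{\xi(h_x)}\big]\le C_\tau\,e^{a^2/2+\tau b^2}D .
\end{equation}
Moreover,
\begin{equation}\label{eq: moments O}
\sum_x\bE\big[Y_{x,r}^\e\,e^{cO_{x,r}^2}\big]\le CD .
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\|k_x\|_\bH\le a'$ and $\|k_x\|_\infty\le b'\e$ for all $x$. By \eqref{eq: CM} and \eqref{eq: gap},
\[
\bE\big[Y_{x,r}^\e\,e^{\xi(k_x)}\big]\le e^{a'^2/2}\,\bE\,Y_{x,r}^\e(f+k_x)\le e^{a'^2/2}\,\bE\,Y_{x,r}^{(1+2b')\e}(f).
\]
Summing and using the definition of $S$, we get
\begin{equation}\label{eq: bounded shift}
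\sum_x\bE\big[Y_{x,r}^\e\,e^{\xi(k_x)}\big]\le Ce^{a'^2/2}(1+2b')^\kappa D .
\end{equation}

We reduce to this case by splitting frequencies. We may assume $a\le b$. Fix an integer $J$ and put $s=2^Jr$. Write $h_x=\sum_{i\geq0}h_{x,i}$, where $h_{x,0}$ has frequencies at least $1/s$, and $h_{x,i}$ has frequencies in $[2^{-i}/s,2^{1-i}/s)$ for $i\geq1$. This is a finite sum. By the definition of $|\cdot|_r$ and by \eqref{eq: Bernstein},
\begin{gather*}
\|h_{x,0}\|_\bH\le a,\qquad\|h_{x,i}\|_\bH\le C2^{-(J+i)\gamma}b\quad(i\geq1),\\
\|h_{x,i}\|_\infty\le C2^{(J+i)\alpha}b\,\e\quad(i\geq0).
\end{gather*}
Let $t_0=1+\tau$ and $t_i=C'_\tau2^{i\gamma}$ for $i\geq1$, with $C'_\tau$ chosen so that $\sum_{i\geq0}1/t_i=1$. Apply H\"older's inequality with these exponents, and then \eqref{eq: bounded shift} with $k_x=t_ih_{x,i}$. Since $\sum i/t_i<+\infty$, the left side of \eqref{eq: moments} is at most
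\[
C_{\tau,J}(1+b)^\kappa\exp\big((1+\tau)a^2/2+CC'_\tau2^{-2J\gamma}b^2\big)D .
\]
Taking $J$ large gives \eqref{eq: moments}.

Let $Q$ be the measure on pairs $(f,x)$ with density $Y_{x,r}^\e(f)/D$ with respect to the product of $\bP$ and the counting measure. By \eqref{eq: linear} and \eqref{eq: moments}, Lemma \ref{lem: chaining} applies to $F_{x,r}f$ under $Q$. This is \eqref{eq: moments O}.
\end{proof}

\begin{prop}\label{prop: S}
The function $S$ is bounded, and
\begin{equation}\label{eq: tails}
\sum_x\bE\big[{\bf 1}_{\cA_{x,r}}\,e^{cO_{x,r}^2}\big]\le Cr^{-n\alpha}.
\end{equation}
\end{prop}

\begin{proof}
Let $\e=r^\alpha$. We split $\bE\,Y_{x,r}^\e$ according to whether $O_{x,r}>M$ or not. By \eqref{eq: sum} and \eqref{eq: moments O}, for a large constant $M$,
\begin{equation}\label{eq: boot}
\e^{-\kappa}p(\e)\le\tfrac12S(\e)+Cr^{n\alpha}\sum_x\bP(\cA_{x,r}\cap\{O_{x,r}\le M\}).
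\end{equation}
By Lemma \ref{lem: local} there is $\delta=Cr^\alpha\geq\e$ such that $Y_{x,r}^\delta\geq3/4$ on the last event. Put
\[
\mathcal D_x:=\Omega_r\cap\{Y_{x,r}^\delta\geq3/4\},\qquad h_x:=A\delta\Lambda_{x,r},
\]
with $A$ as in Lemma \ref{lem: well}. By \eqref{eq: S2}, $|h_x|_r\le C$.

If $f-h_x\in\mathcal D_x$, then $\mu_f(B(x,Kr))\geq cr^{n\alpha}$ by Lemma \ref{lem: well}. The mass of $\mu_f$ is $\vol(\theta)$, so this happens for at most $Cr^{-n\alpha}$ points $x$. By \eqref{eq: CM},
\[
\sum_x\bE\big[{\bf 1}_{\mathcal D_x}e^{-\xi(h_x)}\big]\le C\sum_x\bP(f-h_x\in\mathcal D_x)\le Cr^{-n\alpha}.
\]
On the other hand, \eqref{eq: moments} at level $\delta$ gives
\[
\sum_x\bE\big[{\bf 1}_{\mathcal D_x}e^{\xi(h_x)}\big]\le Cr^{-n\alpha}S(\e).
\]
By the Cauchy-Schwarz inequality, $\sum_x\bP(\mathcal D_x)\le Cr^{-n\alpha}S(\e)^{1/2}$. Since $r^{-2n}\bP(f\notin\Omega_r)$ is bounded, \eqref{eq: boot} becomes
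\[
\e^{-\kappa}p(\e)\le\tfrac12S(\e)+CS(\e)^{1/2}+C .
\]
We proved this for small $\e$, and it is trivial for the other values once $C$ is large. Taking the supremum over $\e'\geq\e$ gives $S(\e)\le\frac12S(\e)+CS(\e)^{1/2}+C$. Hence $S$ is bounded.

On $\cA_{x,r}\cap\{k\le O_{x,r}<k+1\}$, Lemma \ref{lem: local} gives $Y_{x,r}^{\e_k}\geq3/4$ with $\e_k=C(k+1)r^\alpha$. By \eqref{eq: moments O}, the sum over $x$ of the probabilities of these events is at most $C(k+1)^\kappa e^{-ck^2}r^{-n\alpha}$. Summing over $k$ proves \eqref{eq: tails}, with a smaller $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: size}]
Let $I$ be the set of $x\in X_r$ such that $B(x,r)$ meets $\cC_f$. Then $\#I\asymp\cN_f(r)$, and both upper bounds are contained in Proposition \ref{prop: S}. By Lemma \ref{lem: local}, the Cauchy-Schwarz inequality and \eqref{eq: tails},
\[
\vol(\theta)\le Cr^{n\alpha}\,\bE\sum_{x\in I}(1+O_{x,r})^n\le Cr^{n\alpha/2}(\bE\,\#I)^{1/2}.
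\]
Thus $\bE\,\#I\geq cr^{-n\alpha}$. By \eqref{eq: tails} this remains true if we only count the points with $O_{x,r}\le M$, for $M$ large. Lemma \ref{lem: local} and \eqref{eq: sum} then give $p(Cr^\alpha)\geq cr^{\alpha\kappa}$.
\end{proof}

\section{The Hausdorff measure formula}

Theorem \ref{thm: main} is the combination of Propositions \ref{prop: upper} and \ref{prop: lower} below.

\subsection{Bounding the Monge-Amp\`ere measure from above}

\begin{prop}\label{prop: upper}
Almost surely, $\mu_f(E)\le c_{n,\alpha}\cH^g(E)$ for all Borel sets $E\subset X$.
\end{prop}

\begin{proof}
Fix $\tau\in(0,1)$, and $R\geq2$ with $\fm(R)\le\fm+\tau$. Let $\cK$ be the closure in $C(\bD)$ of
\[
\{(1-\Pi)\f\;:\;\f\in C_c^\infty(\bC^n),\ \|\f\|_{\dot H}\le1\}.
\]
It is convex, and compact by \eqref{eq: cutoff}.

\medskip
{\bf Step 1:} there is $\eta>0$ such that
\begin{equation}\label{eq: near K}
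\int_U\MA(P_3F)\le(\fm+2\tau)(\diam U)^{n\alpha}
\end{equation}
whenever $\dist(F,\cK)\le2\eta$ and $U\subset\overline\bB_{3/2}$ is compact with $\frac1{8R}\le\diam U\le\frac1{2R}$.

Otherwise we find counterexamples $F_j\to F\in\cK$ and $U_j\to U$. Then
\[
\int_U\MA(P_3F)\geq(\fm+2\tau)(\diam U)^{n\alpha}.
\]
But $F$ is a uniform limit of functions $(1-\Pi)\f$ as above. Applying \eqref{eq: scaling} to these, on small closed neighborhoods of $U$, bounds the same integral by $\fm(R)(\diam U)^{n\alpha}$. This is a contradiction.

\medskip
{\bf Step 2:} put $t_r:=\sqrt{2(1+\tau)\log\log(1/r)}$, and call $x\in X_r$ \emph{exceptional} if $\dist(F_{x,r}f/t_r,\cK)\geq\eta$. We claim that
\begin{equation}\label{eq: exceptional}
\bE\sum_{x\text{ exceptional}}\mu_f(B(x,r))\le Ct_r^{n+\kappa}e^{-t_r^2/(2+\tau)} .
\end{equation}

Only balls meeting $\cC_f$ contribute. By Lemma \ref{lem: local} and \eqref{eq: tails}, those with $O_{x,r}>Mt_r$ contribute at most $Ce^{-t_r^2}$ if $M$ is large. For the other exceptional points, $F_{x,r}f/t_r$ lies in the compact set
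\[
\cK':=\{F\in C(\bD)\;:\;\Pi F=0,\ \|F\|_{C^\beta}\le M,\ \dist(F,\cK)\geq\eta\}.
\]
By the Hahn-Banach theorem, each $F\in\cK'$ is strictly separated from $\cK$ by a signed measure. Composing it with $1-\Pi$, we may assume that it annihilates the affine functions. Since $\cK$ is compact, weak approximation lets us replace it by a function $\nu\in C_c^\infty(\bB_3)$ with the same two properties. The supremum of $\nu$ over $\cK$ is $\|\nu\|_{\dot H^*}$. By compactness of $\cK'$ there are thus finitely many such $\nu$, with $\|\nu\|_{\dot H^*}=1$, such that the sets $\{\int\nu F>1\}$ cover $\cK'$.

Fix one of them and write $\int\nu F_{x,r}f=\xi(h_x)$. By \eqref{eq: linear} and Lemma \ref{lem: blowup}, $|h_x|_r\le C$ and $\|h_x\|_\bH\to1$ uniformly. When $O_{x,r}\le Mt_r$, Lemma \ref{lem: local} gives
\[
\mu_f(B(x,r))\le Ct_r^nr^{n\alpha}Y_{x,r}^\e,\qquad\e=Ct_rr^\alpha .
\]
Apply \eqref{eq: moments} to $sh_x$, with a small enough parameter in place of $\tau$. As $S$ is bounded, we get for all $s>0$ and small $r$
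\[
\sum_x\bE\big[Y_{x,r}^\e{\bf 1}_{\{\xi(h_x)>t_r\}}\big]\le Ct_r^\kappa r^{-n\alpha}e^{-st_r+(2+\tau)s^2/4}.
\]
The choice $s=2t_r/(2+\tau)$ proves \eqref{eq: exceptional}.

\medskip
{\bf Step 3:} the right side of \eqref{eq: exceptional} is summable over $r=2^{-j}$. So almost surely, $\mu_f$-almost every $y$ lies in only finitely many exceptional balls of dyadic radius.

Let $y$ be such a point and $U\ni y$ a compact set of small positive diameter. Choose a dyadic $r$ with $\frac1{5R}\le r^{-1}\diam U\le\frac2{5R}$, and $x\in X_r$ with $y\in B(x,r)$. Since $\alpha<2$, the function
\[
F:=t_r^{-1}\big(F_{x,r}f+r^{-\alpha}\vartheta_x\circ z_x^{-1}(r\,\cdot)\big)
\]
is within $2\eta$ of $\cK$. Rescale $P_\theta(f)+\vartheta_x$ in the same way, subtracting the same affine function. This gives a psh minorant of $F$ whose Monge-Amp\`ere measure is carried by its contact set with $F$. By \eqref{eq: local} and \eqref{eq: near K}, as $\diam U\to0$,
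\[
\mu_f(U)\le(\fm+2\tau)\,t_r^n\,(\diam z_x(U))^{n\alpha}=\big((\fm+2\tau)(2+2\tau)^{n/2}+o(1)\big)\,g(\diam U).
\]

Take $c'>(\fm+2\tau)(2+2\tau)^{n/2}$. Let $E_k$ be the set of $y\in E$ such that $\mu_f(U)\le c'g(\diam U)$ for all compact $U\ni y$ of diameter less than $1/k$. These sets increase. Their union has full measure in $E$, because $\mu_f$ has no atoms. Covering $E_k$ by small compact sets shows that its outer $\mu_f$-measure is at most $c'\cH^g(E)$. We let $k\to+\infty$, and then $\tau\to0$ along a sequence.
\end{proof}

\subsection{Bounding the Monge-Amp\`ere measure from below}

Fix $\tau\in(0,a_0)$, the data of Lemma \ref{lem: profile}, and a compact set $E_0\subset\Amp(\theta)$. By Lemma \ref{lem: blowup} and \eqref{eq: S2}, the functions \eqref{eq: W} satisfy
\[
\|r^\alpha W_{x,r}\|_\bH\le1+C_0\tau
\]
for small $r$, with $C_0$ independent of $\tau$. For small $\rho>0$ we put
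\[
L:=\log(1/\rho),\qquad t:=\frac{1-\tau}{1+C_0\tau}\sqrt{2\log L},
\]
and we let $\mathcal R$ be the set of radii $2^{-j}$ in $[\rho^{1/2},\rho^{1/4}]$. Thus $\#\mathcal R\asymp L$. Let $\cB_{x,\rho}$ be the set of $f$ such that $\cC_f$ meets $B(x,\rho)$ and
\begin{equation}\label{eq: bad}
\mu_f(N_{x,r})<(1-2\tau)\,\fm\,t^n(r\diam N)^{n\alpha}\quad\text{for all }r\in\mathcal R .
\end{equation}

\begin{lemma}\label{lem: bad}
For $\rho$ small and $x\in E_0$ we have $\bP(\cB_{x,\rho})\le L^{-\tau/2}\,\bP(\cA_{x,\rho})+2\rho^{3n}$.
\end{lemma}

\begin{proof}
We translate parts of $\cB_{x,\rho}$ in about $L$ different directions, and show that the translates lie in $\cA_{x,\rho}$ and overlap little. Constants may depend on $\tau$.

\medskip
{\bf Step 1:} the field is of moderate size at half of the scales. Consider the seminorm
\[
T(f):=\Big(\sum_{r\in\mathcal R}O_{x,r}(f)^2+\xi(r^\alpha W_{x,r})^2\Big)^{1/2}.
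\]
We have $\bE T^2\le CL$, and we claim that $T\le C\|\cdot\|_\bH$ on $\bH$. At $f=h\in\bH$ the functional $\xi(w)$ takes the value $\langle w,h\rangle_\bH$. The last term of \eqref{eq: W} is harmless, as $\|r^\alpha\Lambda_{x,\sqrt r}\|_\bH\le Cr^{\alpha/2}$. For the rest, Lemma \ref{lem: Sobolev} gives, for both choices of sign,
\[
O_{x,r}(h)+r^\alpha\big|\langle\f(z_x/r)+\tau\Lambda_{x,r},h\rangle_\bH\big|\le Cr^{\pm\gamma}\|h\|_{(\alpha\pm\gamma)} .
\]
Let $h^{(i)}$ be the part of $h$ with frequencies in $[2^i,2^{i+1})$. For $r=2^{-j}$ the left side is then at most $C\sum_i2^{-\gamma|i-j|}\|h^{(i)}\|_\bH$. Young's inequality proves the claim.

By Gaussian concentration, outside an event of probability at most $2\rho^{3n}$ we have $T(f)^2\le CL$ and $f\in\Omega_{\rho^{1/4}}$. In that case, for a suitable constant $M$, at least half of the radii $r\in\mathcal R$ satisfy
\begin{equation}\label{eq: moderate}
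O_{x,r}(f)\le M,\qquad|\xi(r^\alpha W_{x,r})|\le M .
\end{equation}
Let $\cB^r$ be the set of $f\in\cB_{x,\rho}\cap\Omega_{\rho^{1/4}}$ satisfying \eqref{eq: moderate}. Then
\begin{equation}\label{eq: many}
\sum_{r\in\mathcal R}\bP(\cB^r)\geq cL\big(\bP(\cB_{x,\rho})-2\rho^{3n}\big).
\end{equation}

\medskip
{\bf Step 2:} the translates. Put $h_r:=tr^\alpha W_{x,r}$, so that $\|h_r\|_\bH^2/2\le(1-\tau)\log L$. By \eqref{eq: CM} and \eqref{eq: moderate},
\begin{equation}\label{eq: translate}
\bP(\cB^r+h_r)=\bE\big[{\bf 1}_{\cB^r}e^{-\xi(h_r)-\|h_r\|_\bH^2/2}\big]\geq L^{\tau-1}e^{-Mt}\,\bP(\cB^r).
\end{equation}
If $f\in\cB^r$, pick $y\in\cC_f\cap B(x,\rho)$. Since $h_r\geq0$ and $\f$ vanishes near $0$, \eqref{eq: gap} gives
\[
G_{f+h_r}(y)\le h_r(y)\le Ct\,\rho^\alpha(\rho/r)^{2-\alpha}\le\rho^\alpha .
\]
Hence $\cB^r+h_r\subset\cA_{x,\rho}$.

\medskip
{\bf Step 3:} the overlap. Let $r,s\in\mathcal R$ with $s^\alpha\le L^{-2}r^\alpha$. Suppose that $f+h_r=f'+h_s$ with $f\in\cB^r$ and $f'\in\cB^s$. For $\rho$ small,
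\[
\|f'-f-h_r\|_\infty=\|h_s\|_\infty\le CLts^\alpha\le\eta\,tr^\alpha/8 .
\]
We also have $f\in\Omega_r\cap\cA_{x,r}$ and $O_{x,r}(f)\le M$, and $t\to+\infty$ as $\rho\to0$. So Lemma \ref{lem: sharp} applies with $\delta=tr^\alpha$. It shows that $f'$ violates \eqref{eq: bad} at the radius $r$, although $f'\in\cB_{x,\rho}$. The two translates are therefore disjoint.

It follows that a function belongs to at most $C\log L$ of the sets $\cB^r+h_r$. With \eqref{eq: many} and \eqref{eq: translate} we obtain
\[
C\log L\cdot\bP(\cA_{x,\rho})\geq cL^\tau e^{-Mt}\big(\bP(\cB_{x,\rho})-2\rho^{3n}\big).
\]
Since $t=O(\sqrt{\log L})$, the lemma follows.
\end{proof}

\begin{prop}\label{prop: lower}
Almost surely, $c_{n,\alpha}\cH^g(E)\le\mu_f(E)$ for all Borel sets $E\subset\cC_f\cap\Amp(\theta)$.
\end{prop}

\begin{proof}
We keep the notation above and set
\[
c':=(1-3\tau)\Big(\frac{1-\tau}{1+C_0\tau}\Big)^nc_{n,\alpha},\qquad K:=\frac{4}{\diam N}.
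\]
Call a compact set $U$ of small positive diameter \emph{heavy} if $\mu_f(U)\geq c'g(\diam U)$. Call a point $y$ \emph{good} if there are heavy sets $U$ of arbitrarily small diameter with $\dist(y,U)\le K\diam U$.

For $r\in\mathcal R$ we have $\diam N_{x,r}=(1+o(1))\,r\diam N\geq\rho$. So for small $\rho$, a set $N_{x,r}$ violating \eqref{eq: bad} is heavy, and lies within distance $K\diam N_{x,r}$ of each point of $B(x,\rho)$. Let $y\in\cC_f$ be an interior point of $E_0$ which is not good. Then for all small $\rho$, $y$ lies in a ball $B(x,\rho)$ with $x\in X_\rho\cap E_0$ and $f\in\cB_{x,\rho}$. By Lemma \ref{lem: bad} and \eqref{eq: tails},
\[
\bE\sum_{x\in X_\rho\cap E_0}{\bf 1}_{\cB_{x,\rho}}\,g(\diam B(x,\rho))\le CL^{-\tau/2}(\log L)^{n/2}.
\]
This is summable along $\rho=\exp(-2^i)$. Hence, almost surely, $\cH^g$-almost every point of $\cC_f$ in the interior of $E_0$ is good.

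Let $E'$ be a set of good points and $V\supset E'$ an open set. Consider the heavy sets contained in $V$ and of diameter at most $s$. By the Vitali covering lemma there is a disjoint subfamily $(U_i)$ such that each of these sets meets some $U_i$ of at least half its diameter. This subfamily is countable, and
\[
c'\sum_ig(\diam U_i)\le\mu_f(V).
\]
Let $y\in E'$ lie outside the closed set $U_1\cup\dots\cup U_k$. A small enough heavy set near $y$ is contained in $V$ and avoids this union. So $y$ is within distance $(2K+2)\diam U_i$ of some $U_i$ with $i>k$. As $g$ is doubling, we have covered $E'$ by sets of diameter at most $(4K+5)s$, with total $g$-sum at most
\[
\sum_{i\le k}g(\diam U_i)+C_K\sum_{i>k}g(\diam U_i).
\]
Letting $k\to+\infty$ and then $s\to0$ gives $c'\cH^g(E')\le\mu_f(V)$.

By outer regularity, $c'\cH^g(E)\le\mu_f(E)$ for all Borel sets $E\subset\cC_f$ contained in the interior of $E_0$. We conclude by letting $\tau\to0$ and $E_0$ increase to $\Amp(\theta)$, both along sequences.
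\end{proof}

\section{Supports and the twisted K\"ahler-Ricci flow}\label{sec: flow}

We now derive Corollary \ref{cor: dim}. For a given obstacle the contact set can be larger than the support of the measure, but this has probability zero.

\begin{lemma}\label{lem: support}
Almost surely the support of $\mu_f$ is $\cC_f$.
\end{lemma}

\begin{proof}
Let $V$ be an open coordinate ball, and $h\geq0$ a smooth function with $\{h>0\}=V$. Let $\mathcal Z$ be the set of $f\in C(X)$ such that $\cC_f$ meets $V$ and $\mu_f(V)=0$. If $f\in\mathcal Z$ and $t>0$, then
\[
P_\theta(f+th)\le f+th=P_\theta(f)\quad\mu_f\text{-almost everywhere}.
\]
By the domination principle $P_\theta(f+th)=P_\theta(f)$. So $\cC_{f+th}$ does not meet $V$, and $f+th\notin\mathcal Z$. The translates $\mathcal Z+th$, $t\in\mathbb R$, are thus pairwise disjoint. If $\bP(\mathcal Z)>0$, they would all have positive probability by \eqref{eq: CM}, which is impossible. We conclude by letting $V$ run over a countable basis.
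\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: dim}]
By Theorem \ref{thm: size} and the Borel-Cantelli lemma, almost surely $\cN_f(2^{-j})\le j^22^{jn\alpha}$ for large $j$. So $\cC_f$ has upper Minkowski dimension at most $n\alpha$. By Lemma \ref{lem: support} and Theorem \ref{thm: main}, each nonempty relatively open subset of $\cC_f$ has positive $\cH^g$-measure, hence Hausdorff dimension at least $n\alpha$. This proves (i).

Assume now that $\theta$ is a K\"ahler form. Since $P_\theta(sf)=sP_{\theta/s}(f)$, Theorem \ref{thm: main} shows that almost surely
\[
\mu_{sf}=c_{n,\alpha}\,s^n\,{\bf 1}_{\cC_{sf}}\cH^g\quad\text{for all rational }s>0 .
\]
Let $t>0$ be arbitrary and pick a rational $s\in(0,t)$. The function $v:=(s/t)P_\theta(tf)$ is $\theta$-psh. It satisfies $v\le P_\theta(sf)\le sf$, with equalities on $\cC_{tf}$. Hence $X(t)\subset\cC_{tf}\subset\cC_{sf}$, and the last set has finite $\cH^g$-measure. Moreover, by \eqref{eq: contact},
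\[
(s/t)^n\mu_{tf}\le{\bf 1}_{\cC_{tf}}\theta_v^n\le\mu_{sf}.
\]
Integrating over $X(t)$ gives $\vol(\theta)\le c_{n,\alpha}t^n\cH^g(X(t))$. This proves (ii).
\end{proof}

Finally, if the index of the field is at least $2$, then almost surely $f\in C^a(X)$ for all $a<2$. The proof of Lemma \ref{lem: local} gives $\mu_f(B(x,r))\le C_{f,a}r^{na}$ for each such $a$. The support of $\mu_f$ therefore has dimension $n\min(\alpha,2)$ for every index $\alpha>0$.

\end{document}
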